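\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\PP{\mathbf P}
\def\H{\mathcal H}
\def\hh{\overline{\mathcal H}}
\def\mm{\overline{\mathcal M}}
\def\sE{\mathsf E}
\DeclareMathOperator{\age}{age}

\begin{document}
\title{The Kodaira classification of Hurwitz spaces with ordered branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $\H_g^k$ be the complex Hurwitz space of degree $k$ covers $C\to\PP^1$ of genus $g$, simply branched over $b=2g+2k-2$ \emph{ordered} points and taken up to automorphisms of the target. It is irreducible of dimension $b-3$. We write $\hh_g^k$ for the coarse space of the normalized stack of admissible covers \cite{HM,ACV}, and $\mathfrak b\colon\hh_g^k\to\mm_{0,b}$ for the finite branch map.

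Farkas and Mullane \cite{FM} proved that the canonical class of the stack is big for $g\geq2$ and $k\geq3$, and that the canonical class of the coarse space is big for $g\ge2$ and $k=3$. These results concern particular singular or stacky models and do not determine the Kodaira dimension of a resolution. General type is obtained in \cite{FM} for $g\geq22$, $k\geq\frac{g+2}2$, and for $g\geq12$, $k\geq g+1$, by mapping to moduli spaces of pointed curves. Our first result determines the Kodaira dimension in all cases.

\begin{maintheorem}\label{main}
Let $g\geq0$ and $k\geq3$. Then $\hh_g^k$ is of general type if and only if $g+k\geq5$. The threefolds $\hh_1^3$ and $\hh_0^4$ have Kodaira dimension $0$, and the curve $\hh_0^3$ is rational.
\end{maintheorem}

Since $\hh_g^2\cong\mm_{0,2g+2}$ is rational, the classification is complete. Pluricanonical forms on a resolution give pluricanonical forms on the coarse space and on the stack, so Theorem \ref{main} contains both results of \cite{FM} on the canonical class.

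The unordered space $\hh_{g,k}=\hh_g^k/\mathfrak S_b$ is unirational for $k\leq5$ and uniruled for $k\geq g+2$, see \cite{FM}. Our second result shows that one need not pass to a cover of degree $b!$ to reach general type. With finitely many exceptions, degree two is enough.

\begin{maintheorem}\label{quot}
Let $k\geq3$. Assume that $g\geq2$ and $(g,k)\neq(2,3)$, or that $k\geq21$. Then $\hh_g^k/\Gamma$ is of general type for every subgroup $\Gamma\subset\mathfrak S_b$ containing no transposition. In particular, the double cover $\hh_g^k/\mathfrak A_b$ of $\hh_{g,k}$ is of general type.
\end{maintheorem}

We do not decide the finitely many cases with $g+k\geq5$ omitted from Theorem \ref{quot}.

The main difficulty for $k\geq4$ is the boundary divisor where two branch points with disjoint transpositions collide. Along it $\mathfrak b$ is ramified on the stack but not on the coarse space. We compensate for this with a new pseudo-effective class, constructed in Section 2. It comes from the Hodge index theorem on the Galois closure of the cover, applied to the representation of $\mathfrak S_k$ with partition $(k-2,2)$. We then work directly on a resolution. There the local monodromy around a boundary divisor must preserve the cover, which rules out the divisors along which our forms could have poles.

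Several ingredients are borrowed. The strategy of finding a positive boundary representative is that of \cite{FM}, and for $(g,k)=(2,3)$ we also need the simplest case of the divisor of Logan \cite{Log} used there. The inequality of Section 2 is an instance of the positivity of the N\'eron--Tate height, with vertical corrections as in \cite{Zh}. Our criterion for general type is a version of the Reid--Tai criterion used in \cite{HM}, in which vanishing along the boundary makes up for the singularities; compare \cite{CCM}. Quotients of $\mm_{g,n}$ by groups without transpositions were studied by Schwarz \cite{Sch}.

\section{Boundary divisors and pluricanonical forms}

We assume $k\geq3$ and $b\geq6$, and we set $G=\mathfrak S_k$ and $\hh=\hh_g^k$. A smooth cover is encoded, up to conjugation, by transpositions $t_1,\ldots,t_b$ that generate $G$ and have product $1$.

\subsection{Nodes and blocks}
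A node $e$ of the target $R$ of an admissible cover divides the branch points into two \emph{sides} $I$ and $J$. We take $i:=|I|\leq b/2$ and call $I$ the \emph{short side}. On a nearby smooth cover, the vanishing cycle of $e$ has monodromy $u$. It bounds two discs, with monodromy groups $G_I$ and $G_J$. We write $T_e$ for the Dehn twist about this cycle.

A \emph{block} of $I$ is an orbit $O$ of $G_I$ with $n_O\geq2$ elements, so that $G_I=\prod_O\mathfrak S_O$. The \emph{shape} of $O$ is $(i_O,n_O)$, where $i_O$ is the number of $t_j$, $j\in I$, supported in $O$. Blocks of $J$ are defined in the same way. By Riemann--Hurwitz,
\begin{equation}\label{RH}
i_O\geq n_O-2+\#\{\text{cycles of $u$ on }O\}.
\end{equation}
We call $e$ \emph{connected of shape $(i,n)$} if the short side has a single block, and this block has size $n\geq3$. When $i=2$, we say that $e$ is of type $\sE_1$, $\sE_2$ or $\sE_3$ according to the order of $u$. The corresponding shapes are $(2,2)$, twice $(1,2)$, and $(2,3)$.

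The \emph{type} of $e$ consists of $G_I,G_J,u$ and the numbers $i_O$, up to conjugation. It is locally constant on the preimage of a boundary divisor of $\mm_{0,b}$. This preimage is therefore a disjoint union of Cartier divisors indexed by types. A \emph{weight} is a real function $w$ on types, and $D_w$ is the corresponding combination of these Cartier divisors. On a one-parameter family with smooth general fibre one has
$$\deg D_w=\sum_e\ell_e\,w(e),$$
where $e$ runs over the nodes of the targets and the total space of the targets has local equation $xy=s^{\ell_e}$ at $e$.

Let $\psi=\mathfrak b^*(\psi_1+\cdots+\psi_b)$. We call $w$ a \emph{minorant} if $\psi-D_w$ is pseudo-effective. Minorants form a convex set. By \cite{BDPP}, a class is pseudo-effective if it has non-negative degree on every complete curve meeting $\H_g^k$.

\begin{proposition}\label{basic}
The weights
$$w_0(e)=\frac{i(b-i)}{b-1},\qquad w_1(e)=\frac23\sum_{m}\Bigl(m-\frac1m\Bigr),$$
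where $m$ runs over the cycle lengths of $u$, are minorants. More precisely, $\psi=D_{w_0}$ and $\psi=D_{w_1}+8\lambda$, where $\lambda$ is the Hodge class.
\end{proposition}

\begin{proof}
The first relation is standard on $\mm_{0,b}$, see \cite[Proposition 1.2]{FM}. The second is the formula of \cite{KKZ,GK}, whose proof we recall for all $g\geq0$. In a one-parameter family, the $j$th ramification section has self-intersection $-\psi_j/2$. Riemann--Hurwitz therefore gives $\omega^2=\frac32\psi-k\sum\ell_e$ for the source curves. These have $\delta=\sum_e\ell_e\sum_m1/m$ nodes, counted with multiplicity. Now use $12\lambda=\omega^2+\delta$ and the nefness of $\lambda$.
\end{proof}

\subsection{A criterion for general type}
Let $\Gamma\subset\mathfrak S_b$, let $X_\Gamma\to\hh/\Gamma$ be a projective resolution, and let $\pi\colon X\to X_\Gamma$ be the normalization in the function field of $\hh$. Consider the finitely many prime divisors $\Delta\subset X$ which lie over the boundary or along which $\pi$ ramifies.

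Let $\tau$ be a local equation of $\Delta$ at a general point. The inertia group is cyclic of some order $d$, generated by an element $\sigma\in\Gamma$ that multiplies $\tau$ by $e^{2\pi\sqrt{-1}/d}$. This element acts on the stable pointed curve $R$ corresponding to the point. Near $[R]\in\mm_{0,b}$ take as coordinates the smoothing parameters $\xi_e$ of the nodes, together with $\sigma$-eigenfunctions $y_j$ giving coordinates on the stratum of $R$. Write their eigenvalues as $e^{2\pi\sqrt{-1}\alpha_j}$, with $0\leq\alpha_j<1$. For a weight $w$ put $a=w-1$ and
$$\age(\sigma)=\sum_j\alpha_j,\qquad \ell_e=\frac{\operatorname{ord}_\Delta\xi_e}{d},\qquad Q(\Delta)=\age(\sigma)+\sum_e\ell_e\,a(e).$$

\begin{proposition}\label{crit}
Let $w$ be a minorant with $Q(\Delta)\geq1$ for all $\Delta$. Then $K_{X_\Gamma}$ is pseudo-effective. If moreover $Q(\Delta)>1$ whenever $R$ is singular, then $X_\Gamma$ is of general type.
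\end{proposition}

\begin{proof}
Let $\partial$ be the boundary of $\mm_{0,b}$. The class $\kappa_1=K_{\mm_{0,b}}+\partial=\sum\psi_j-\partial$ is ample. It is locally generated by $\bigwedge d\xi_e/\xi_e\wedge\bigwedge dy_j$. Since $y_j$ is divisible by $\tau^{d\alpha_j}$, this form has order at least $d\age(\sigma)-1$ along $\Delta$. It is regular along all other divisors of $X$. As $\pi$ has ramification index $d$ along $\Delta$, the class $\pi^*K_{X_\Gamma}$ is the sum of an effective divisor and
$$\varepsilon\,\mathfrak b^*\kappa_1+(1-\varepsilon)(\psi-D_w)+\sum_\Delta d\Bigl(\age(\sigma)+(1-\varepsilon)\sum_e\ell_ea(e)-1\Bigr)\Delta .$$
Take $\varepsilon=0$ for the first statement and a small $\varepsilon>0$ for the second.
\end{proof}

Since only finitely many $\Delta$ occur, strict inequalities $Q(\Delta)>1$ survive small perturbations of $w$.

\subsection{Local monodromy}
A small loop around $\pi(\Delta)$ determines a mapping class $\varphi$ of the $b$-pointed sphere which \emph{preserves the isomorphism class of the cover}. It permutes the vanishing cycles and the complementary pieces according to $\sigma$. Over any part of $R$ on which $\sigma^N$ is the identity, $\varphi^N$ equals $\prod T_e^{N\ell_e}$.

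Suppose that a mapping class preserves the cover and is the identity on the piece containing the base point. Then it acts on the monodromy as conjugation by some $z\in G$, and $z$ commutes with the $t_j$ of that piece. If the class restricts to $T_e^\ell$ on an adjacent disc $I$, then $u^{-\ell}z$ centralizes $G_I$. In particular,
\begin{equation}\label{z}
z=u^\ell\ \text{ on every block of $I$ of size at least }3.
\end{equation}

\begin{lemma}\label{twist}
(i) If $T_e$ or $T_e^2$ preserves the cover, then $u^2=1$. If $T_e$ does, then every $2$-cycle of $u$ is a block of one of the two sides.

(ii) Let $R$ be a chain of three components with nodes $e_1,e_2$. Suppose the branch points on one end form a single block, of shape $(n-1,n)$ with $n\geq3$. Then $T_{e_1}T_{e_2}$ does not preserve the cover.
\end{lemma}

\begin{proof}
(i) Suppose $T_e^\ell$ preserves the cover, and put the base point on the side $J$. Then $z$ is trivial on the blocks of $J$ of size at least $3$. By \eqref{z}, $u^\ell$ is trivial on every cycle of $u$ lying in blocks of size at least $3$ on both sides. Both claims follow.

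(ii) Put the base point on the middle component. Let $u_1,u_2$ be the monodromies around the two ends, and let $O$ be the given block, belonging to the first end. By \eqref{RH} and \eqref{z}, $z=u_1$ is an $n$-cycle on $O$. The transpositions of the middle component commute with $z$, so they are disjoint from $O$. Hence $u_2=u_1^{-1}$ on $O$, and $O$ lies in a block of the second end. Now \eqref{z} gives $u_1=z=u_1^{-1}$ on $O$, a contradiction.
\end{proof}

\section{A pseudo-effective class via the Galois closure}

We use a real orthogonal representation $V$ of $G$ with $V^G=0$, and unit vectors $v_t\in V$ indexed equivariantly by the transpositions.

For $k=3$, let $V$ be the plane and let the $v_t$ be three unit vectors with sum zero. Put $\nu=1$.

For $k\geq5$, let $V$ be the space of real functions on the edges of the complete graph on $k$ vertices that have sum zero at each vertex. Let $v_t$ be the normalized projection to $V$ of the indicator function of the edge $t$. Put $\nu=\binom{k-2}2$. The relations $\sum_{y\ne x}v_{(x\,y)}=0$ give, for $t\neq t'$,
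\begin{equation}\label{gram}
\langle v_t,v_{t'}\rangle=-\frac1{k-2}\ \text{ if $t,t'$ overlap},\qquad \langle v_t,v_{t'}\rangle=\frac1\nu\ \text{ if $t,t'$ are disjoint}.
\end{equation}
The case $k=4$ will be reduced to $k=3$.

For a node $e$, let $v_I$ be the orthogonal projection of $\sum_{j\in I}v_{t_j}$ to $V^{G_I}$, and define $v_J$ similarly. Set
$$h(e)=\max\bigl\{2\langle v_I,\alpha\rangle+2\langle v_J,\alpha'\rangle-|\alpha-\alpha'|^2:\ \alpha\in V^{G_I},\ \alpha'\in V^{G_J}\bigr\}.$$
The maximum exists because $V^{G_I}\cap V^{G_J}=0$. Clearly $h(e)\geq\max(|v_I|^2,|v_J|^2)$.

\begin{proposition}\label{hodge}
The weight $h$ is a minorant.
\end{proposition}

\begin{proof}
Let $S\to\hh$ be a complete curve meeting the interior. After a base change we have a family of admissible $G$-covers $\widetilde{\mathcal C}\to\mathcal R$ over $S$. We may assume that the preimage of each branch section $p_j$ consists of $|G|/2$ disjoint sections. Such a section $y$ has as stabilizer a transposition $t_y$, and $y^2=-\psi_j/2$. The surface $\widetilde{\mathcal C}$ has at worst $A_n$ singularities.

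We intersect divisors with coefficients in $V$ by means of the inner product. The divisor $A=\sum_yv_{t_y}\otimes y$ satisfies $A^2=-\frac{|G|}4\deg\psi$. Its degree on a fibre lies in $V^G=0$. The Hodge index theorem, applied to each coordinate in an orthonormal basis, gives $(A+\Phi)^2\leq0$ for every vertical $V$-valued divisor $\Phi$.

Let $e$ be a node of a fibre of $\mathcal R$, and let $\alpha,\alpha'$ attain $h(e)$. Let $Z_I,Z_J$ be the connected components of the preimages of the two sides of $e$ that meet at a chosen point over $e$. Their stabilizers are $G_I$ and $G_J$. Put
$$\Phi_e=\frac{\ell_e}2\Bigl(\sum_{\gamma\in G/G_I}\gamma\alpha\otimes\gamma Z_I+\sum_{\gamma\in G/G_J}\gamma\alpha'\otimes\gamma Z_J\Bigr).$$
Then $A\cdot\Phi_e=\frac{|G|}4\ell_e\bigl(\langle v_I,\alpha\rangle+\langle v_J,\alpha'\rangle\bigr)$.

The intersection number of two vertical divisors is minus a sum over the nodes of the fibres. A node $xy=s^{\ell}$ contributes $1/\ell$ times the inner product of the jumps of the two coefficients across it. The coefficients of $\Phi_e$ jump only over $e$. If $u$ has order $m$, there are $|G|/m$ nodes over $e$, each with $\ell=\ell_e/m$. Therefore
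$$\Phi_e^2=-\tfrac{|G|}4\ell_e|\alpha-\alpha'|^2,\qquad \Phi_e\cdot\Phi_{e'}=0\quad\text{for }e\neq e'.$$
The inequality $(A+\sum_e\Phi_e)^2\leq0$ now reads $\deg\psi\geq\sum_e\ell_eh(e)$.
\end{proof}

Our basic minorant is the convex combination
$$w_*=\frac{(b-1)w_0+\nu h}{M},\qquad M:=b-1+\nu .$$

For $k=3$, a side with $j$ points whose block has size $2$ gives $h\geq j^2$. Together with Lemma \ref{twist}(i), this yields the following bounds for $a=w_*-1$:
\begin{equation}\label{three}
\begin{gathered}
a\geq1\ \text{ on }\sE_1,\qquad a\geq1-\tfrac4b\ \text{ on }\sE_3,\qquad a\geq2-\tfrac9b\ \text{ if }i\geq3,\\
a\geq3-\tfrac{16}b\ \text{ if }i\geq4,\qquad h\geq9,\ a\geq2\ \text{ if $i=3$ and $T_e$ preserves the cover}.
\end{gathered}
\end{equation}

For the rest of this section let $k\geq5$. Put $P=(k-1)(k-4)$, so that $M=2g+\binom k2=b+P/2$, and define
$$F(i,n)=i(b-i)+i^2\,\frac{(k-n)(k-n-1)}{n(n-1)}.$$

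\begin{lemma}\label{blocks}
(i) One has $Mw_*(e)\geq\sum_OF(i_O,n_O)$, the sum being over the blocks of the short side.

(ii) Suppose that $e$ is connected of shape $(i,n)$, that $u\neq1$, and that $T_e$ preserves the cover. Then $Mw_*(e)\geq F(i,n)+M-1$. If $(i,n)=(3,3)$, then $Mw_*(e)\geq F(3,3)+b+P$.
\end{lemma}

\begin{proof}
(i) Let $\bar v_O$ be the average of the $v_t$ with $t$ supported in $O$, so that $v_I=\sum i_O\bar v_O$. By \eqref{gram},
$$\nu|\bar v_O|^2=\frac{(k-n_O)(k-n_O-1)}{n_O(n_O-1)},\qquad \nu\langle\bar v_O,\bar v_{O'}\rangle=1\quad\text{for }O\neq O'.$$
Hence $i(b-i)+\nu|v_I|^2=\sum_OF(i_O,n_O)$.

(ii) By Lemma \ref{twist}(i), the block $O$ of $I$ contains a block of $J$ of size $2$. Let $t$ be the corresponding transposition, and put $\eta=\langle v_I+v_J,v_t\rangle$. The projection of $v_t$ to $V^{G_I}$ is $\bar v_O$, so $|v_t-\bar v_O|\leq1$. Taking $\alpha=v_I+\eta\bar v_O$ and $\alpha'=\eta v_t$ gives $h\geq|v_I|^2+\eta^2$. Moreover
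$$\eta\geq i|\bar v_O|^2+1+\frac{|J|-1}\nu .$$
Thus $\nu\eta^2\geq\nu+2|J|-2\geq M-1$. For shape $(3,3)$ we have $i|\bar v_O|^2+1=\frac{2(k-3)}{k-2}$, whence $\nu\eta^2\geq\frac{2(k-3)^3}{k-2}+2(b-4)\geq P+b$.
\end{proof}

The function $F(i,n)$ is strictly increasing in $i$ for $0\le i\leq b/2$. Direct substitution gives
\begin{align}
F(i,2)&=ib+\tfrac12i^2P,\label{F2}\\
F(n-1,n)&=(n-1)\Bigl(2g+\frac{k(k-1)}n\Bigr)\geq\frac{2(n-1)}nM,\label{Fpol}\\
F(n,n)&=2M+2g(n-2)-n+\frac{(k-n)(k-n-1)}{n-1}.\label{Fnn}
\end{align}
In particular $F(3,3)=6g+\frac32(k-1)(k-2)\geq\frac95M$.

\begin{lemma}\label{triv}
Let $n\geq3$ and $2n-2\leq i\leq b/2$. Then $F(i,n)>2b+P=2M$. If $g\geq2$ or $k\geq9$, then $F(i,n)>2b+\frac74P$.
\end{lemma}

\begin{proof}
We may take $i=2n-2$. The function
$$F(2n-2,n)-2b=4(n-1)\Bigl(g+\frac{(k-1)(k-n)}n\Bigr)-2b$$
is concave in the real variable $n\in[3,\frac{g+k+1}2]$. Its values at the endpoints are
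$$4g+\tfrac43(k-1)(2k-9)\qquad\text{and}\qquad\frac{2(g+k-1)}{g+k+1}\,(g^2+k^2-4k-1).$$
Both increase with $g$. For $g=0$ they exceed $P$ when $k\geq5$, and they exceed $\frac74P$ when $k\geq9$. For $g=2$ they exceed $\frac74P$ when $k\geq5$.
\end{proof}

\section{The Kodaira dimension of $\hh_g^k$}

In this section $\Gamma$ is trivial. The $\ell_e$ are then positive integers, $Q(\Delta)=\sum\ell_ea(e)$, and $\prod T_e^{\ell_e}$ preserves the cover. We call $\sum\ell_e$ the \emph{length} of $\Delta$. We start from $a=w_*-1$.

\medskip
\noindent\emph{Proof of Theorem \ref{main}.} {\bf (i) The case $k\geq5$.} Lemma \ref{blocks}(i) and the formulas following it give these bounds.
\begin{itemize}
\item If $e$ is not connected, then $a(e)\geq1$, with equality only for type $\sE_2$.
\item If $e$ is connected, then $a(e)\geq\frac13$, with equality only for type $\sE_3$. Moreover $a(e)>\frac12$ unless the shape is $(2,3)$ or $(3,4)$.
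\end{itemize}
Suppose that all nodes of $\Delta$ are connected and the length is at most $2$. We claim that $Q(\Delta)>1$.

Lemma \ref{twist} excludes nodes of shape $(2,3)$. It also excludes shape $(3,4)$, unless there are two nodes and the short side in question consists of the middle component and an end with two points. That end would give a node of shape $(2,3)$, so this case does not occur either. Hence $a>\frac12$ on all nodes, which settles length $2$.

In length $1$, if $u=1$ then $a>1$ by \eqref{RH} and Lemma \ref{triv}. If $u\neq1$, Lemma \ref{blocks}(ii) gives $a\geq\frac13+\frac{M-1}M>1$. This proves the claim.

It follows that $Q(\Delta)\geq1$ for all $\Delta$. Equality requires either a single node of type $\sE_2$ with $w_*=2$, or only nodes of type $\sE_3$, all with $w_*=\frac43$. On $\sE_2$ we have $w_1=2$ and $h\geq2+2/\nu$. On $\sE_3$ we have $w_1=\frac{16}9$. So for $0<\varepsilon'\ll\varepsilon\ll1$ the minorant
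$$(1-\varepsilon-\varepsilon')w_*+\varepsilon w_1+\varepsilon'h$$
has $Q>1$ throughout, and Proposition \ref{crit} applies.

\smallskip
\noindent{\bf (ii) The case $k=3$, $g\geq1$.} By Lemma \ref{twist}, no node of type $\sE_3$ occurs in length at most $2$. Then \eqref{three} shows that $Q\geq1$ always. In particular, the canonical class of a resolution of $\hh_1^3$ is pseudo-effective.

For $b\geq8$, equality $Q=1$ requires length $1$ and $w_*(e)=2$. It also requires either type $\sE_1$, or $b=8$, $i=4$ and $u=1$. Since $h\geq4$ on $\sE_1$, the minorant $(1-\varepsilon)w_*+\varepsilon h$ settles $b\geq10$.

Let $b=8$, that is, $g=2$. For two ramification points $x_j,x_{j'}$, the determinant of the evaluation of abelian differentials at $x_j,x_{j'}$ is a section of $\frac12(\psi_j+\psi_{j'})-\lambda$. It is not identically zero. Otherwise, by irreducibility and symmetry, any two ramification points would be hyperelliptic conjugates. The section vanishes along the divisors of type $\sE_1$ with short side $\{j,j'\}$, since there both points lie on a rational bridge.

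Let $\chi$ be the indicator function of $\sE_1$. Summing over the $28$ pairs and using Proposition \ref{basic}, we find that
$$\tfrac72\psi-28\lambda-D_\chi=\tfrac72D_{w_1}-D_\chi$$
is effective. So $w'=w_*+\varepsilon(\chi-\frac72w_1)$ is a minorant. As $w_1=0$ when $u=1$, this raises the weight of $\sE_1$ and leaves the other equality case unchanged. In that other case $w_0=\frac{16}7>2$. Therefore $(1-\varepsilon')w'+\varepsilon'w_0$ has $Q>1$ throughout for $0<\varepsilon'\ll\varepsilon\ll1$.

\smallskip
\noindent{\bf (iii) The case $k=4$, $g\geq1$.} The surjection $\mathfrak S_4\to\mathfrak S_3$ sends transpositions to transpositions. It induces a finite surjective $\mathfrak S_b$-equivariant map
\begin{equation}\label{resolvent}
\H_g^4\longrightarrow\H_{g+1}^3\qquad(g\geq0).
\end{equation}
By (ii), $\hh_g^4$ is of general type for $g\geq1$.

\smallskip
\noindent{\bf (iv) The cases $b\leq6$.} The curve $\hh_0^3$ is a degree $4$ cover of $\mm_{0,4}$ with profile $(3,1)$ over each of the three boundary points, so it is rational.

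A smooth projective threefold with pseudo-effective canonical class has non-negative Kodaira dimension \cite{Mi,Mo}. Hence $0\leq\kappa(\hh_1^3)\leq\kappa(\hh_0^4)$, by (ii) and \eqref{resolvent}. It remains to prove that $\kappa(\hh_0^4)\leq0$.

The Wronskian of a pencil of binary quartics defines a finite map $\mathrm{Gr}(2,5)\to\PP^6$, which pulls $\mathcal O(1)$ back to the Pl\"ucker class. Set
$$Z=\mathrm{Gr}(2,5)\times_{\PP^6}(\PP^1)^6 .$$
The relative dualizing sheaf of $(\PP^1)^6\to\PP^6$ is the pullback of $\mathcal O(5)$, while $K_{\mathrm{Gr}(2,5)}=\mathcal O(-5)$. So $Z$ is Gorenstein with trivial dualizing sheaf. It is finite, flat and generically \'etale over $\mathrm{Gr}(2,5)$. A dense open subset maps onto $\H_0^4$, with the $\mathrm{PGL}_2$-orbits as fibres. Thus $Z$ is integral. Its normalization $Z'$ has an effective anticanonical divisor, namely the conductor, so $h^0(mK_{Z'})\leq1$ for $m\geq1$.

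The three vector fields generating the action are independent wherever at least three of the six points are distinct, hence outside codimension $2$. There, contraction with their wedge product makes $K_{Z'}$ a subbundle of $\Omega^3_{Z'}$. Generically this subbundle is the pullback of the canonical bundle of $\H_0^4$. A pluricanonical form on a resolution of $\hh_0^4$ pulls back to a tensor that is regular in codimension one, and so gives a section of $mK_{Z'}$. All plurigenera are therefore at most $1$. \hfill$\Box$

\section{Quotients by groups without transpositions}

We now work under the hypotheses of Theorem \ref{quot}. By \eqref{resolvent} we may assume $k\neq4$. Thus $b\geq10$, with equality only for $k=3$. We first need a stronger minorant.

\begin{lemma}\label{weights}
There is a minorant $w=a+1$ with the following properties.
\begin{enumerate}
\item[(a)] $a>\frac12$ always, and $a>\frac34$ if $i\geq3$.
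\item[(b)] $a>1$ if $i\leq4$, unless $e$ is connected of shape $(2,3)$ or $(3,4)$.
\item[(c)] If $T_e$ preserves the cover, then $a>1$. If in addition $i=3$, then $a>2$.
\item[(d)] Let $b\geq12$. If the short side consists of two or three pairs of type $\sE_3$ whose $3$-cycles are pairwise equal or disjoint, then $a>\frac32$.
\item[(e)] Let $b=10$ and $\delta=\frac1{24}$. Then $a>\frac35-\delta$ on $\sE_3$, and $a>\frac75-\delta$ if $i\geq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=3$, the minorant $(1-\varepsilon)w_*+\varepsilon h$ works by \eqref{three}. For $k\geq5$, put $\beta=\frac38P$ and $w=(Mw_*+\beta w_1)/(M+\beta)$. By Lemma \ref{blocks}(i), $w(e)\geq\sum_OW(O)$, summed over the blocks of the short side. Here, for a block of shape $(i,n)$,
$$W(O)=\frac{F(i,n)+\beta w_1(O)}{M+\beta},\qquad M+\beta=b+\tfrac78P,$$
and $w_1(O)$ is the contribution to $w_1$ of the cycles in $O$.

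If $n=2$, then \eqref{F2} gives $W\geq i$, with equality only for $i=1$. If $n\geq3$ and $u|_O=1$, then $W>2$ by \eqref{RH} and Lemma \ref{triv}. In the following table the last column is positive under our hypotheses, so $W>\gamma$ in each row.
$$\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|l}
(i,n)&w_1(O)&\gamma&F+\beta w_1(O)-\gamma(M+\beta)\\\hline
(2,3)&16/9&3/2&g+(k-1)(k-20)/48\\
(3,3)&1&2&2g+(k-1)(k-12)/8\\
(3,4)&5/2&7/4&5g/2+(k-1)(5k-36)/32\\
(4,3)&16/9&5/2&3g+(k-1)(55k-332)/48\\
(4,4)&\geq16/9&2&\geq4g+(k-1)(3k-28)/12\\
(4,5)&16/5&2&4g+(k-1)(5k-36)/20\\
(6,3)&0&5/2&7g+(k-1)(61k-324)/16
\end{array}$$

We claim that $W>\frac74$ for every block with $n\geq3$ other than shape $(2,3)$. We may assume $u|_O\neq1$.

Suppose $u|_O$ is not a transposition, so that $w_1(O)\geq\frac{16}9$. For $n\geq8$ the claim follows from \eqref{Fpol}. For $n\leq7$ and $i\geq n$, formula \eqref{Fnn} gives $F>2M$. For $i=n-1$, the value $W$ increases with $n$, and the row $(3,4)$ applies.

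Suppose $u|_O$ is a transposition, so that $i\geq i_0:=2n-3$. For $n=3$ use the row $(3,3)$. For $n\geq4$ put $m=k-n$. Since $i_0^2\geq2n(n-1)$ and $b-i_0\geq g+k-1$,
\begin{align*}
F(i,n)-2b&\geq(i_0-2)(b-i_0-2)-4+2m(m-1)\\
&\geq3g+(2k-2m-5)(k-3)-4+2m(m-1)\geq3g+\tfrac32k^2-9k+9 .
\end{align*}
Hence $F+\beta-\frac74(M+\beta)\geq\frac72g+\frac{11}{32}P-k+\frac52>0$, proving the claim.

These bounds give (a), (b) and (d). For (c), use Lemma \ref{twist}(i). When $e$ is connected and $u\neq1$, use also Lemma \ref{blocks}(ii), noting that $\frac{M-1}{M+\beta}\geq\frac12$ and $b+P>M+\beta$.

The required inequalities are strict except possibly when $i\leq3$ and all blocks have shape $(1,2)$. There $w\geq i$ and $h>i$, so replacing $w$ by $(1-\varepsilon)w+\varepsilon h$ finishes the proof.
\end{proof}

We apply Proposition \ref{crit} to this weight. Fix $\Delta$. If $\sigma=1$, then $Q(\Delta)>1$ by (a) and (c). We therefore assume $\sigma\neq1$.

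\subsection{Ages}
Let $Y$ be a component of $R$ with $n_Y$ special points. Let $s$ be the length of its $\sigma$-orbit and $r$ the order of $\sigma^s$ on $Y$. The orbit contributes to $\age(\sigma)$ the number $\frac12(s-1)(n_Y-3)$, plus the age of $\sigma^s$ on $\mathcal M_{0,n_Y}$.

If $r\geq2$, suppose that the special points form $q$ free orbits and $c\leq2$ fixed points. We call $(r,q,c)$ the \emph{signature} of $Y$. The tangent space of $\mathcal M_{0,n_Y}$ is $\bigl(\bigoplus_pT_pY\bigr)/\mathfrak{sl}_2$, summed over the special points. So the age of $\sigma^s$ is at least $\frac{q(r-1)}2$ minus $1$, $\frac{r-1}r$ or $0$, for $c=0,1,2$ respectively. It is smaller than $1$ only for the following signatures, listed with lower bounds for the age:
$$\begin{array}{c|c|c|c|c|c|c|c|c}
2,1,1&3,1,1&2,2,1&4,1,1&2,1,2&2,2,0&3,1,0&2,3,0&4,1,0\\\hline
0&1/3&1/2&3/4&1/2&0&0&1/2&1/2
\end{array}$$
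In each of these cases $n_Y\leq6$. Hence $Q(\Delta)\geq1$ if $R$ is smooth. From now on $R$ is singular, and we suppose for a contradiction that $Q(\Delta)\leq1$. Then every component with $r\geq2$ appears in the table.

\subsection{Tails}
A \emph{root} is a component of $R$ such that each connected component of its complement carries at most $b/2$ marked points. There is either one root or two adjacent ones. If $\sigma$ fixes a root, choose one. A \emph{tail} is then a connected subcurve cut off by a node $e$ and not containing the chosen root. If $\sigma$ interchanges two roots, we count the two halves of $R$, and the subcurves cut off inside them, as tails. In all cases the marked points of a tail form a short side of $e$.

For a tail, let $Y$ be its component through $e$, with invariants $s$ and $r$ as above. Let $L$ be the sum of the $\ell_{e'}$ over the orbit of $e$. The \emph{cost} of the tail is the contribution to $Q$ of all components and nodes in its orbit, including $e$.

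A tail is \emph{free} if $\sigma^s$ is the identity on the other component through $e$. Two interchanged halves are also declared free. The action on $\xi_e$ shows that $L$ is a multiple of $1/r$ for a free tail. In general $L$ is a multiple of $1/\mathrm{lcm}(r,r')$, where $r'$ is the order of $\sigma^s$ on the other component. Thus always $L\geq\frac1{12}$.

A tail that is not free is attached at a fixed point of a component with $r'\geq2$. If $r'=2$, it costs more than $\frac14$. Indeed, either $r\leq2$ and $L\geq\frac12$, or $Y$ contributes at least $\frac13$.

\begin{lemma}\label{tails}
Every free tail costs more than $\frac14$ and is of one of the following kinds.
\begin{enumerate}
\item[(T1)] It has two marked points. It costs more than $\frac12$ unless it has type $\sE_3$ and $L=\frac12$, in which case we call it \emph{exceptional}.
\item[(T2)] It is irreducible, $s=1$, and $\sigma$ acts on its marked points trivially or as a transposition. It costs more than $\frac34$.
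\item[(T3)] It is irreducible, $s=1$, it has three cyclically permuted marked points, and $L\in\{\frac13,\frac23\}$. It costs more than $\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the number $i$ of marked points. The case $i=2$ follows from (a) and (b). Let $i\geq3$, so that $a(e)>\frac34$.

If $r=1$, then $e$ alone costs more than $\frac34$. So $Y$ carries no further tails, $n_Y\geq4$, and $s=1$. This is (T2).

For the signatures $(2,1,2)$, $(2,2,1)$ and $(4,1,1)$, the component $Y$ and the node $e$ cost more than $\frac78$. Again there are no further tails, and $s=1$. The first signature gives (T2). For the other two, $i=4$ and (b) makes the cost exceed $1$.

For the signature $(3,1,1)$, the component $Y$ and the node $e$ cost more than $\frac7{12}$. If there are no further tails, then $s=1$ and $L<1$, which is (T3).

It remains to exclude the signature $(r,1,1)$, with $r\in\{2,3\}$, when $r$ smaller tails are attached to $Y$. These are free and are moved by $\sigma$, so they are of kind (T1). Here $Y$ and $e$ cost more than $\frac12$, using (b) if $r=2$. The smaller tails are therefore exceptional. The class $\varphi^{2rs}$ is the identity on the piece corresponding to $Y$, and a single twist on each smaller tail. By \eqref{z}, their $3$-cycles $u_j$ are all cycles of one permutation. Hence they are pairwise equal or disjoint. If $b\geq12$, then (d) makes the cost exceed $\frac34+\frac14$ for $r=2$, and $\frac13+\frac12+\frac14$ for $r=3$.

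If $b=10$, then $k=3$, $r=2$ and $u=u_1^2$. By (e) the cost exceeds $1-\delta$. Thus $L=\frac12$, and $R$ has no nodes outside the orbit of our tail. The component to which the tail is attached then carries $10-4s>0$ marked points. Put the base point there and consider $\varphi^{4s}$. It twists twice along $e$ and once along each smaller tail. So $z=u^2u_1=u_1^5$ is a $3$-cycle in $\mathfrak S_3$ commuting with a transposition, which is absurd.
\end{proof}

\noindent\emph{Proof of Theorem \ref{quot}.} By Lemma \ref{tails}, every tail moved by $\sigma$ has two marked points and costs more than $\frac14$. In particular $\sigma$ does not interchange two roots. Let $Y$ be the chosen root.

\smallskip
\noindent{\bf (i) Suppose that $\sigma$ acts non-trivially on $Y$}, with signature $(r,q,c)$.

If $c=0$, then $10\leq b\leq2qr$. This forces the signature $(2,3,0)$ and at least two orbits of tails. If $c=2$, at least two of the three orbits of special points consist of nodes. In both cases $Q>\frac12+\frac14+\frac14$.

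If $c=1$, the free orbits account for at least $b/2\geq5$ and at most $2qr\leq8$ marked points. So the signature is not $(2,1,1)$, one of the free orbits consists of nodes, and the fixed special point is a node. The signature $(4,1,1)$ gives $Q>\frac34+\frac14$, and the signature $(2,2,1)$ gives $Q>\frac12+\frac14+\frac14$.

For the signature $(3,1,1)$ we have $b\leq12$. The root and its three moved tails cost more than $\frac7{12}$. Let $Y'$ be the adjacent component fixed by $\sigma$. If $b=12$, then $Y'$ is also a root. We use it in place of $Y$, unless it too has signature $(3,1,1)$, in which case $Q>\frac76$. If $b=10$, one of the following holds, by (e):
\begin{itemize}
\item $\sigma$ has order $1$ or $3$ on $Y'$, and the node $Y\cap Y'$ costs more than $\frac13(\frac75-\delta)$;
\item $Y'$ has signature $(2,1,1)$, and this node and the tails on $Y'$ cost more than $\frac16(\frac75-\delta)+\frac14$;
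\item $Y'$ contributes at least $\frac12$ to the age.
\end{itemize}
Each of these amounts exceeds $\frac5{12}$, so $Q>1$.

\smallskip
\noindent{\bf (ii) Suppose that $\sigma$ is the identity on $Y$.} All tails attached to $Y$ are free, and there are at most three of them. A tail of kind (T2) would be the only one, making $\sigma$ trivial or a transposition. So each tail has at most three marked points, and $Y$ carries a marked point.

Put the base point on $Y$ and let $z$ be the permutation attached to $\varphi$. Let $\Sigma$ be the union of the cycles of $z$ whose length is divisible by $3$. The transpositions of $Y$ commute with $z$, so they are disjoint from $\Sigma$.

For each tail, $z$ permutes its blocks and commutes with its $u$. A block on which $u$ is transitive is therefore contained in $\Sigma$ or disjoint from it. Any other block has shape $(2,2)$ or $(3,3)$, and is the only such block of its tail. Then $z$ preserves it and $z^2=1$ on it, so it is disjoint from $\Sigma$.

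Hence $\Sigma$ is invariant under all the $t_j$. It misses the support of a transposition of $Y$, so it is empty. On an exceptional tail, $\varphi^2$ is a single twist, and \eqref{z} would give $z^2=u$ on a block of size $3$. So no tail is exceptional.

Every tail now costs more than $\frac12$, so there is exactly one. Since $\sigma$ is neither trivial nor a transposition, it is of kind (T3). Then $\varphi^3=T_e^{3L}$ preserves the cover, with $3L\in\{1,2\}$. Lemma \ref{twist}(i) gives $u^2=1$, so $a(e)>1$ by (b). From $1\geq Q\geq\frac13+La(e)$ we get $L=\frac13$. But then $T_e$ preserves the cover, so $a(e)>2$ by (c), and $Q>1$. This contradiction shows that Proposition \ref{crit} applies. \hfill$\Box$

\end{document}
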